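\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\cD{{\mathcal D}}
\def\cZ{{\mathcal Z}}
\def\cR{{\mathcal R}}
\def\Sg{\varSigma}
\def\e{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\ip#1#2{\langle #1,#2\rangle}

\begin{document}

\title{Uniform finiteness in the Plateau problem for polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal discs spanning a simple polygon with $n$ vertices in $\R^3$ form at most $N(n)$ connected families and have at most $N(n)$ different areas. The discs themselves, unstable and branched ones included, are at most $N(n)$ in number for almost every polygon, and for every polygon such that the half-turns about its edge directions generate a finite group.
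\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Polygons, minimal discs}
Let $\Gamma\subset\R^3$ be a simple closed polygon with vertices $P_1,\dots,P_n$, numbered modulo $n$, and with no two consecutive edges collinear. Its \emph{directions} $e_j$ and \emph{lengths} $\ell_j$ are defined by
\[
 P_{j+1}-P_j=\ell_je_j,\qquad |e_j|=1,\quad \ell_j>0 .
\]
Denote by $\HH$ the upper half-plane and by $\overline\HH$ its closure in the Riemann sphere.

\begin{Def}
A \emph{minimal disc} spanning $\Gamma$ is a continuous map $X\colon\overline\HH\to\R^3$ which is harmonic and weakly conformal in $\HH$ and takes $\partial\HH$ homeomorphically onto $\Gamma$.
\end{Def}

Branch points are allowed, and no stability is assumed. To get rid of reparametrizations, we require that the \emph{prevertices} $t_j\in\partial\HH$, defined by $X(t_j)=P_j$, satisfy
\[
 -1=t_1<t_2=0<t_3<\dots<t_n=1 .
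\]
The set of normalized discs, with the uniform topology, is denoted by $\cD(\Gamma)$. It is nonempty and compact \cite[Chapter 4]{dhs}.

Two classical questions concern the size of this set. In 1978 Nitsche asked for a proof that it is finite for every polygon, see \cite{nitsche,jakob06}. The second question, raised for general contours, is whether the number of solutions can be estimated through geometric data of the boundary, see \cite[\S4.15]{dhs}. The total curvature does not serve this purpose \cite{bohme}. For a polygon the natural candidate is the number of vertices.

\subsection{Principal results}
The first theorem applies to all polygons.

\begin{Thm}\label{thm:all}
For every $n$ there is a number $N(n)$ with the following property. For any polygon $\Gamma$ with $n$ vertices, $\cD(\Gamma)$ is a union of at most $N(n)$ subsets, each homeomorphic to a point or to an open ball, and the area is constant on each of these subsets.
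\end{Thm}

Thus $N(n)$ bounds the number of connected components, the number of isolated discs and the number of different areas. The bound holds however short the edges, however sharp the angles and however knotted the polygon. The next two theorems exclude continuous families. Let $R_j\in SO(3)$ be the half-turn about $e_j$,
\[
 R_jx=2\ip x{e_j}e_j-x .
\]

\begin{Def}
A polygon is \emph{rational} if $R_1,\dots,R_n$ generate a finite group.
\end{Def}

Polygons with edges parallel to the coordinate axes are rational. So are those whose edges are parallel to two-fold axes of a fixed cube or icosahedron. A third example is a polygon with vertical and horizontal edges, the horizontal directions differing by rational multiples of $\pi$.

\begin{Thm}\label{thm:rational}
A rational polygon with $n$ vertices spans only finitely many minimal discs, and their number is at most $N(n)$.
\end{Thm}

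The bound does not depend on the order of the group. Now fix arbitrary directions $e_1,\dots,e_n$. The length vectors of polygons with these directions form an open subset of the linear space $\{\sum\ell_je_j=0\}$.

\begin{Thm}\label{thm:generic}
For any fixed directions, the polygon spans at most $N(n)$ minimal discs unless its length vector belongs to a finite union of analytic submanifolds of positive codimension. In particular, the bound holds for almost all polygons with $n$ vertices.
\end{Thm}

These theorems solve Nitsche's problem for rational and for generic polygons, and show that the number of vertices controls the number of solutions whenever the latter is finite. They do not solve Nitsche's problem in full: we cannot exclude a continuous family for a non-rational polygon in the exceptional set of Theorem~\ref{thm:generic}. The proof gives no explicit value of $N(n)$.

\subsection{Planar polygons}\label{sec:planar}
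If $\Gamma$ lies in a plane, then so does $X$, by the maximum principle. Hence $X$ is holomorphic or antiholomorphic, and by the argument principle it is the Riemann map onto the interior of $\Gamma$. In this case $\cD(\Gamma)$ is one point and all three theorems are trivial.

\subsection{Earlier results}
Tomi \cite{tomi} proved that a real analytic curve spans finitely many discs of least area. B\"ohme and Tromba \cite{bt} proved finiteness for a generic smooth curve. In $\R^4$ a smooth curve can span a continuum of discs \cite{morgan}.

For polygons, Heinz \cite{heinz79,heinz83} showed that the minimal discs are among the critical points of a real analytic function of the prevertices, and Sauvigny \cite{sauvigny} obtained a uniqueness theorem for small total curvature. The strongest finiteness results known to us are due to Jakob. They concern \emph{extreme} polygons, that is, non-planar polygons on the boundary of a bounded convex set. For such a polygon every immersed stable disc is an isolated point of $\cD(\Gamma)$, so there are finitely many of them \cite{jakob07}. Their number stays bounded near any extreme polygon without right angles \cite{jakob06}. Together with the first of these results, Theorem~\ref{thm:all} makes the second one global.

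\begin{Cor}
An extreme polygon with $n$ vertices spans at most $N(n)$ immersed stable minimal discs.\qed
\end{Cor}

The relation between polygonal contours and Fuchsian equations goes back to Riemann, Weierstrass and Garnier. A modern account, aimed at existence, is given by Desideri \cite{desideri}.

\section{Definability}

\subsection{Strategy}
By the Schwarz reflection, a minimal disc is the real part of a multivalued function on the sphere, ramified at the prevertices. As the polygon varies, these points may collide in any pattern. Novikov and Yakovenko \cite{ny} met the same difficulty when counting zeros of solutions of Fuchsian systems. Their \emph{isomonodromic reduction} separates clusters of singular points by annuli, and compares the solution in each annulus with a solution $z^A$ of an Euler system having the same monodromy. The estimates are uniform provided that this monodromy has its spectrum on the unit circle. For minimal discs the spectral condition is automatic, because the monodromy consists of Euclidean motions.

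We use this reduction to obtain, instead of an inequality, one o-minimal family of functions containing all discs for all $n$-gons. The statement is Theorem~\ref{thm:def} below. It is applied in \S\ref{sec:reflection} and proved in \S\ref{sec:reduction}, and it gives the number $N(n)$.

Continuous families are studied in \S\ref{sec:variation}. The boundary arcs of the conjugate surface lie in $n$ planes, and we show that a family cannot move unless these planes move relative to each other. For generic lengths such a motion is excluded by a variational identity. For rational polygons it is excluded in \S\ref{sec:rational} by an argument based on monodromy. Three proofs which are independent of the main line are placed in the appendices.

\subsection{Definable sets}
\emph{Definable} will mean definable in the structure $\R_{\mathrm{an},\exp}$. This is the class of sets described by first-order formulas involving polynomials, the real exponential, and real analytic functions restricted to compact cubes inside their domains. We use the following theorem of van den Dries and Miller \cite{vddm}.

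A definable set $\cZ\subset\R^k\times\R^m$ is a finite disjoint union of \emph{analytic cells}. Each cell is an analytic submanifold, analytically diffeomorphic to a point or an open cube. Its projection to $\R^k$ is again an analytic cell, and in suitable analytic coordinates the projection is a coordinate projection of cubes. In particular, the fibers of $\cZ$ are unions of a bounded number of analytic cells.

\subsection{Formulation of the definability theorem}
Given real points $t_1<\dots<t_n$, $n\ge2$, put
\[
 \Sg=\{t_1,\dots,t_n\},\qquad I_j=(t_j,t_{j+1})\quad(j<n),\qquad I_n=\partial\HH\smallsetminus[t_1,t_n].
\]

\begin{Def}
The class $\mathcal F(n,d,r)$ consists of bounded holomorphic functions $f\colon\HH\to\C^d$ for which there exist points $t_j$, a bounded holomorphic function $f_-$ in the lower half-plane, and invertible matrices $S_j$ such that:
\begin{enumerate}
\item $f$ continues analytically across $I_j$ as $S_jf_-$;
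\item $\|S_j\|\le r$ and $\|S_j^{-1}\|\le r$;
\item all eigenvalues of all products $S_jS_k^{-1}$ have modulus one.
\end{enumerate}
\end{Def}

The products in (3) are the monodromy matrices along circles centered on the real axis. Thus (3) is the spectral condition of \cite{ny} for such loops.

\begin{Thm}\label{thm:def}
For any $n,d,r$ there is a definable function $\Phi\colon\R^M\times\HH\to\C^d$ such that every $f\in\mathcal F(n,d,r)$ equals $\Phi(q,\cdot)$ for some $q\in\R^M$.
\end{Thm}

\begin{Rem}
Nothing is claimed about $\Phi(q,\cdot)$ for the other values of $q$. This is why we shall not need to solve any Riemann--Hilbert problem. Condition (3) cannot be omitted, as the function $(z/(z-1))^i$ shows. For one fixed local system, the definability of flat sections is proved by Bakker and Mullane \cite{bm}. Here both the singular points and the monodromy vary.
\end{Rem}

\section{Reflection and monodromy}\label{sec:reflection}

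\subsection{The conjugate surface}
Let $X\in\cD(\Gamma)$. Choose a harmonic conjugate $X^*$, which is unique up to a constant vector, and put $F=X+iX^*$. We extend the scalar product to $\C^3$ bilinearly. Conformality then reads
\begin{equation}\label{null}
 \ip{F'}{F'}=0 .
\end{equation}
By the Schwarz reflection principle \cite[\S4.8]{dhs}, $X$ extends harmonically across $I_j$ by the half-turn about the line of the $j$th edge. Consequently
\begin{equation}\label{edge}
 dX\parallel e_j,\qquad dX^*\perp e_j\qquad\text{along }I_j .
\end{equation}
Hence $h_j=\ip{X^*}{e_j}$ is constant on $I_j$, and the continuation of $F$ across $I_j$ is
\begin{equation}\label{reflect}
 F(z)=R_j\overline{F(\bar z)}+c_j,\qquad c_j=P_j-R_jP_j+2ih_je_j .
\end{equation}

The product $R_{j-1}R_j$ is a nontrivial rotation. Write it as $\exp2\pi iA_j$, where $A_j$ is Hermitian with eigenvalues $0,\alpha_j,1-\alpha_j$ and $0<\alpha_j<1$. Let $P_j^*$ be the vector in the span of $e_{j-1},e_j$ whose scalar products with these two vectors are $h_{j-1},h_j$.

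\begin{Lem}\label{lem:vertex}
Near $t_j$ one has
\begin{equation}\label{vertex}
 F(z)=P_j+iP_j^*+(z-t_j)^{A_j}g_j(z-t_j)
\end{equation}
with $g_j$ holomorphic at the origin. In particular, $F$ is continuous on $\overline\HH$, and $F'=O(|z-t_j|^{\kappa-1})$ with some $\kappa>0$.
\end{Lem}

\begin{proof}
The function $F-P_j-iP_j^*$ obeys \eqref{reflect} on $I_{j-1}$ and $I_j$ without the constant terms. Its monodromy around $t_j$ is therefore $R_{j-1}R_j$, and $g_j$ is single-valued. All branches of its real part have a common bound. Hence $F'=O(|z-t_j|^{-1})$, and $F$ grows at most logarithmically. As the eigenvalues of $A_j$ are less than $1$, we get $g_j(\zeta)=o(1/|\zeta|)$, so the singularity of $g_j$ is removable.
\end{proof}

\begin{Lem}\label{lem:inject}
The map $X\mapsto t=(t_1,\dots,t_n)$ is a homeomorphism of $\cD(\Gamma)$ onto its image.
\end{Lem}

\begin{proof}
Let two discs have the same prevertices. Their difference extends across each $I_j$ by an orthogonal map. The square of its norm is thus a single-valued bounded subharmonic function on the sphere minus $\Sg$. It is constant and tends to zero at $\Sg$, so the discs coincide. The map is continuous because the boundary values of each disc are injective. It remains to recall that $\cD(\Gamma)$ is compact.
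\end{proof}

\subsection{The set of all discs}
Denote by $\cZ\subset\R^{3n}\times\R^n$ the set of pairs $(\Gamma,t)$ such that $t$ is the tuple of prevertices of a disc from $\cD(\Gamma)$.

\begin{Prop}\label{prop:cells}
The set $\cZ$ is definable.
\end{Prop}

\begin{proof}
Given a disc, choose $\lambda>\max|c_j|$ and put
\[
 f=\begin{pmatrix}F\\ \lambda\end{pmatrix},\qquad
 f_-(z)=\overline{f(\bar z)},\qquad
 S_j=\begin{pmatrix}R_j&c_j/\lambda\\0&1\end{pmatrix}.
\]
The matrices $S_jS_k^{-1}$ are block triangular with orthogonal diagonal blocks. By \eqref{reflect} and Lemma~\ref{lem:vertex}, $f\in\mathcal F(n,4,2)$.

Hence $(\Gamma,t)\in\cZ$ if and only if, for some $q$, the first three components of $\Re\Phi(q,\cdot)$ extend to a normalized minimal disc spanning $\Gamma$ with the prevertices $t$. Harmonicity, conformality, existence of a continuous extension and its bijectivity on the boundary are all first-order conditions.
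\end{proof}

From now on $N(n)$ is the number of cells in a fixed analytic cell decomposition of $\cZ$. By Lemma~\ref{lem:inject}, every $\cD(\Gamma)$ is a union of at most $N(n)$ cells. If it is finite, it has at most $N(n)$ points.

\section{Isomonodromic reduction}\label{sec:reduction}

In this section we prove Theorem~\ref{thm:def}. A quantity is called \emph{bounded} if it is bounded in terms of $n,d,r$. Put $\delta(z)=\operatorname{dist}(z,\Sg)$.

\subsection{Separation of clusters}
We use \emph{charts} of two kinds, each with a distinguished subset called its \emph{core}.
\begin{enumerate}
\item A \emph{disc} $|z-c|\le\rho$, where $\rho=\delta(c)/2$. Its core is $|z-c|\le\rho/2$.
\item A \emph{ring} $a\le|z-c|\le b$, where $c\in\Sg$, $0\le a<b\le\infty$, and there are no points of $\Sg$ in $a/2<|z-c|<2b$. Its core is $2a\le|z-c|\le b/2$. The points $c$ and $\infty$ are not included.
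\end{enumerate}
On a boundary circle of finite positive radius $\rho$ of any chart one has
\begin{equation}\label{far}
 \delta(z)\ge\rho/2 .
\end{equation}

\begin{Lem}\label{lem:cover}
The set $\C\smallsetminus\Sg$ is covered by the cores of a bounded number of charts.
\end{Lem}

\begin{proof}
For each $j$, the distances $d_{jk}=|t_j-t_k|$, $k\ne j$, cut $(0,\infty)$ into at most $n$ intervals $(d',d'')$. Whenever $16d'\le d''$, take the ring with $c=t_j$, $a=2d'$, $b=d''/2$.

Suppose $z$ is not in the cores of these rings, and let $t_j$ be a nearest point of $\Sg$. Then $d_{jk}/4\le|z-t_j|=\delta(z)\le4d_{jk}$ for some $k\ne j$. The set of such points, for given $j,k$, contains a $(d_{jk}/16)$-net of bounded cardinality. It is covered by the cores of the discs centered at the points of this net.
\end{proof}

\subsection{Comparison with Euler systems}
Let $f\in\mathcal F(n,d,r)$. In each chart we take the branch which continues $f$ from the part of the chart lying in $\HH$. In a disc that does not meet $\HH$ we take $f_-$. Let $H^2$ be the Hardy space of $\C^d$-valued functions in the unit disc, and $\Pi$ the orthogonal projection of $L^2(0,2\pi)$ onto it. We attach an element of $H^2$ to every boundary circle.

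In a disc we write
\begin{equation}\label{disc}
 f(z)=x\Bigl(\frac{z-c}\rho\Bigr),\qquad x=\Pi\bigl[f(c+\rho e^{i\theta})\bigr].
\end{equation}

In a ring the monodromy of $f$ is one of the matrices $M=S_jS_k^{-1}$. As in \cite{ny}, it has a bounded logarithm. Indeed, some ray from the origin makes an angle at least $\pi/d$ with all eigenvalues of $M$. Slit the plane along this ray and define $\ln M$ by the Cauchy integral of the resolvent, over a contour keeping a fixed distance from the spectrum. The resolvent is bounded there by Cramer's rule. Thus $M=\exp2\pi iA$, where $A$ has real spectrum and $\|A\|<\mu$ for an integer $\mu=\mu(d,r)$.

The function $(z-c)^{-A}f(z)$ is single-valued in the ring. We split its Laurent series $\sum f_k(z-c)^k$ into the parts with $k\ge\mu$, $k\le-\mu$ and $|k|<\mu$. This gives
\begin{multline}\label{ring}
 f(z)=\Bigl(\frac{z-c}b\Bigr)^{A+\mu}x^+\Bigl(\frac{z-c}b\Bigr)
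 +\Bigl(\frac{z-c}a\Bigr)^{A-\mu}x^-\Bigl(\frac a{z-c}\Bigr)\\
 +\sum_{|k|<\mu}(z-c)^{A+k}f_k,
\end{multline}
where
\begin{equation}\label{proj}
 x^+=\Pi\bigl[e^{-i\theta(A+\mu)}f(c+be^{i\theta})\bigr],\qquad
 x^-=\Pi\bigl[e^{i\theta(A-\mu)}f(c+ae^{-i\theta})\bigr].
\end{equation}
If $b=\infty$, the first term of \eqref{ring} is absent, because $f$ and $f_-$ are bounded and $\|A\|<\mu$. If $a=0$, the second term is absent for the same reason.

Denote by $\mathbf x$ the list of all the functions $x,x^\pm$ of all charts. It belongs to a Hilbert space $\mathcal H$, a direct sum of a bounded number of copies of $H^2$.

\subsection{Demonstration of Theorem~\ref{thm:def}}
We show that $\mathbf x$ satisfies a Fredholm equation which depends analytically on finitely many bounded parameters.

1. Divide each boundary circle, with center $c$ and radius $\rho$, into $64$ equal arcs. An arc with the midpoint $z_0$ consists of the points
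\[
 z=z_0+(z_0-c)\eta,\qquad \eta=e^{i\sigma}-1,\quad|\sigma|\le\pi/64,
\]
so that $|\eta|<1/20$. Choose a chart whose core contains $z_0$, and let $c'$ be its center. The branch of $f$ used on the arc in \eqref{disc} or \eqref{proj} differs from the branch of the chosen chart by a matrix factor $B$. This factor is a product of a bounded number of the $S_j^{\pm1}$, hence bounded.

2. Suppose the chosen chart is a disc of radius $\rho'$. Then on the arc
\begin{equation}\label{arc1}
 f=B\,x(v+\e\eta),\qquad v=\frac{z_0-c'}{\rho'},\quad\e=\frac{z_0-c}{\rho'} .
\end{equation}
Here $|v|\le1/2$. Since $\rho\le2\delta(z_0)\le5\rho'$ by \eqref{far}, we also have $|\e|\le5$.

Suppose the chosen chart is a ring with radii $a,b$. Put
\[
 \e=\frac{z_0-c}{z_0-c'},\quad \zeta=1+\e\eta,\quad
 v^+=\frac{z_0-c'}b,\quad v^-=\frac a{z_0-c'},\quad U^\pm=(v^\pm)^{\mu\pm A}.
\]
Then $z-c'=(z_0-c')\zeta$, and \eqref{ring} becomes
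\begin{equation}\label{arc2}
 f=B\Bigl(U^+\zeta^{A+\mu}x^+(v^+\zeta)+U^-\zeta^{A-\mu}x^-(v^-/\zeta)
 +\sum_{|k|<\mu}\zeta^{A+k}y_k\Bigr)
\end{equation}
with some vectors $y_k\in\C^d$. Here $|v^\pm|\le1/2$, and $|\e|\le2$ by \eqref{far}. We take $|\arg v^\pm|\le2\pi$. Since $\|A\|<\mu$, it follows that $\|U^\pm\|\le e^{2\pi\mu}$.

In both cases the functions $x,x^\pm$ are evaluated only at points of modulus at most $3/4$.

3. Substitute \eqref{arc1} and \eqref{arc2} into \eqref{disc} and \eqref{proj}, arc by arc. We obtain
\begin{equation}\label{fredholm}
 \mathbf x=K(p)\,\mathbf x+L(p)\,\mathbf y .
\end{equation}
Here $\mathbf y$ is the finite list of all $y_k$, and $p$ is the list of all $A,B,U^\pm,v,v^\pm,\e$. We now treat the entries of $p$ as \emph{independent} variables, each ranging over the closed ball given by its bound. Thus $p$ ranges over a compact set $\Delta$.

The operators $K(p)$ and $L(p)$ are holomorphic in $p$ near $\Delta$. The operator $K(p)$ is compact, since it factors through the restriction to the disc of radius $4/5$. The form of $K$ and $L$ depends only on the kinds of the charts and on the choice of a chart for each arc. There are finitely many possibilities for these data.

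4. Fix one of these possibilities and a point $p_0\in\Delta$. There is an operator $K_0$ of finite rank such that $\|K(p)-K_0\|<1/2$ for $p$ near $p_0$. For such $p$, equation \eqref{fredholm} gives
\[
 \mathbf x=\bigl(1-K(p)+K_0\bigr)^{-1}\bigl(K_0\mathbf x+L(p)\mathbf y\bigr).
\]
Hence $\mathbf x=E(p)\xi$ for some $\xi\in\C^m$, where the linear map $E(p)\colon\C^m\to\mathcal H$ is holomorphic in $p$ and does not depend on $f$. (This is the familiar device behind the Cartan--Serre finiteness theorem.) Cover $\Delta$ by finitely many closed balls inside such neighborhoods. On each ball, the values of the components of $E(p)\xi$ at a point $w$, $|w|\le1/2$, are linear in $\xi$, with coefficients that are restricted analytic functions of $(p,w)$. So these values are definable functions of $(p,\xi,w)$.

5. The function $(A,w)\mapsto w^A$ is definable for $w\in\HH$ and matrices $A$ with real spectrum and $\|A\|<\mu$. Indeed, a Jordan form of $A$ expresses it through $\ln w$ and the scalars $e^{\lambda\ln|w|}e^{i\lambda\arg w}$, in which $\lambda$ is real and $\lambda\arg w$ is bounded. This is the place where the realness of the spectrum is needed.

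Let $q$ list the discrete choices made above, the centers and radii of the charts, and $p$, $\xi$, $A$, $f_k$. For $z\in\HH$ define $\Phi(q,z)$ by \eqref{disc} or \eqref{ring} with $\mathbf x=E(p)\xi$, using the first chart whose core contains $z$. Put $\Phi=0$ wherever this makes no sense. The function $\Phi$ is definable, and by Lemma~\ref{lem:cover} each $f$ has the form $\Phi(q,\cdot)$.\qed

\section{Variation of the conjugate contour}\label{sec:variation}

\subsection{Analytic families}
An \emph{analytic family} is a real analytic map $s\mapsto(\Gamma(s),t(s))\in\cZ$, defined on an open cube, along which the directions $e_j$ are constant. We write $X_s$ for the corresponding disc and normalize its conjugate by $X_s^*(i)=0$, unless stated otherwise.

\begin{Lem}\label{lem:analytic}
In an analytic family, $F_s(z)$ is real analytic in $(s,z)$ for $z\in\overline\HH\smallsetminus\Sg(s)$. The numbers $h_j$ are analytic in $s$, and the functions $g_j(\zeta)$ from \eqref{vertex} are analytic in $(s,\zeta)$ near $\zeta=0$.
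\end{Lem}

This is essentially due to Heinz \cite{heinz79}. A short proof is given in Appendix~\ref{app:analytic}.

Denote by a dot the derivative in some direction of the parameter space, taken at fixed $z$. Our tool is the holomorphic form
\[
 u=\ip{\dot F}{F'}\,dz .
\]
It is regular on $\overline\HH\smallsetminus\Sg$, including the point at infinity. Near $t_j$, formula \eqref{vertex} gives $\dot F=-\dot t_jF'+O(1)$, since $A_j$ is constant. The unbounded term drops out by \eqref{null}, so that
\begin{equation}\label{ugrowth}
 u=O(|z-t_j|^{\kappa-1})\,dz .
\end{equation}
On $I_j$ we have $\dot X-\dot P_j\parallel e_j$ and $\ip{\dot X^*}{e_j}=\dot h_j$. By \eqref{edge},
\begin{equation}\label{imu}
 \Im u=\ip{\dot X}{dX^*}+\ip{\dot X^*}{dX}=\ip{\dot P_j}{dX^*}+\dot h_j\ip{e_j}{dX}\qquad\text{along }I_j .
\end{equation}

\begin{Lem}\label{lem:legendre}
The area of a disc equals $-\frac12\sum\ell_jh_j$. In any analytic family
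\begin{equation}\label{legendre}
 \sum_j(\ell_j\,dh_j-h_j\,d\ell_j)=0 .
\end{equation}
\end{Lem}

\begin{proof}
Twice the area is the Dirichlet integral of $X$. By the Stokes formula and Lemma~\ref{lem:vertex}, it equals $-\oint\ip{X^*}{dX}=-\sum h_j\ell_j$.

By \eqref{ugrowth} and the Cauchy theorem, $\oint_{\partial\HH}u=0$. Integration of \eqref{imu} gives
\[
 \sum_j\ip{\dot P_j}{X^*(t_{j+1})-X^*(t_j)}+\sum_j\ell_j\dot h_j=0 .
\]
After summation by parts, the first sum is $-\sum\ip{\dot\ell_je_j}{X^*(t_{j+1})}=-\sum\dot\ell_jh_j$.
\end{proof}

\subsection{Rigidity}
Adding a vector $c$ to $X^*$ changes $h_j$ by $\ip c{e_j}$. The next lemma says that a nontrivial family must change the $h_j$ in some other way.

\begin{Lem}\label{lem:rigid}
Let $X_s$ be a one-parameter analytic family spanning a fixed non-planar polygon. Suppose that for each $s$ there is $c(s)\in\R^3$ with $\dot h_j=\ip{c(s)}{e_j}$ for all $j$. Then $X_s$ does not depend on $s$.
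\end{Lem}

The proof uses the following uniqueness statement, established in Appendix~\ref{app:boundary}.

\begin{Lem}\label{lem:boundary}
Let $X_0,X_1\in\cD(\Gamma)$. If, for some choice of the conjugates, the curves $F_0(\partial\HH)$ and $F_1(\partial\HH)$ in $\C^3$ coincide, then $X_0=X_1$.
\end{Lem}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
The $e_j$ span $\R^3$, so $c(s)$ is analytic. Subtracting its primitive from $X^*_s$, we may assume that all $h_j$ are constant. By \eqref{imu}, $u$ is real along every $I_j$. It extends by reflection to a single-valued form on the sphere minus $\Sg$, and its singularities are removable by \eqref{ugrowth}. Therefore $u=0$.

Differentiate the identity $\ip{\dot F}{F'}=0$ in $z$, and \eqref{null} in $s$ and in $z$. We find that both $\dot F$ and $F'$ are orthogonal to $F'$ and $F''$. The last two vectors are independent outside a discrete set. Otherwise $F'$ would be a multiple of a constant vector, and the disc would be planar. Hence $\dot F=\lambda F'$ with a meromorphic function $\lambda$. On $I_j$, with $x=\Re z$, we get
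\[
 \dot X=(\Re\lambda)\,\partial_xX-(\Im\lambda)\,\partial_xX^* .
\]
Since $\dot X\parallel e_j$, it follows from \eqref{edge} that $\lambda$ is real there.

Let $\varphi$ be a smooth real $1$-form on $\C^3$, with compact support disjoint from the subspaces $P_j+i\R^3$. Then
\[
 \frac d{ds}\oint_{\partial\HH}F_s^*\varphi=\oint_{\partial\HH}d\varphi(\dot F,F')\,dx=0,
\]
because $\dot F$ and $F'$ are proportional over $\R$ almost everywhere. These integrals determine the Jordan curve $F_s(\partial\HH)$, which therefore does not depend on $s$. Lemma~\ref{lem:boundary} completes the proof.
\end{proof}

\subsection{Demonstration of Theorem~\ref{thm:all}}
By Proposition~\ref{prop:cells} and Lemma~\ref{lem:inject}, $\cD(\Gamma)$ is a union of at most $N(n)$ cells. A cell of positive dimension is an analytic family with constant $\ell_j$. By \eqref{legendre}, the sum $\sum\ell_jh_j$ is constant on it, and so is the area.\qed

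\subsection{Demonstration of Theorem~\ref{thm:generic}}
By \S\ref{sec:planar} we may assume that the directions span $\R^3$. Put $P_1=0$ and decompose into analytic cells the definable set of pairs $(\ell,t)$ corresponding to points of $\cZ$ with the given directions. The polygons with infinitely many discs form the union of the projections of those cells which have fibers of positive dimension. We have to show that none of these projections is open.

Otherwise there is an analytic family with parameters $(\ell,s)$, where $\ell$ runs over an open subset of $\{\sum\ell_je_j=0\}$ and $\partial t/\partial s\ne0$. The exterior derivative of \eqref{legendre} gives $\sum d\ell_j\wedge dh_j=0$. Consequently
\[
 \sum_j m_j\frac{\partial h_j}{\partial s}=0\qquad\text{whenever}\qquad\sum_jm_je_j=0 .
\]
This means that $\partial h_j/\partial s=\ip c{e_j}$ for some vector $c$. By Lemma~\ref{lem:rigid}, $\partial t/\partial s=0$, a contradiction.

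Finally, the set of all $n$-gons with infinitely many discs is definable. By what was just proved it has empty interior, hence measure zero.\qed

\section{Rational polygons}\label{sec:rational}

For a given polygon we are not free to vary the lengths. When the polygon is rational, the monodromy of a family of algebraic curves provides enough variations to replace them.

\subsection{Null triples}
Let $C$ be a compact Riemann surface. A \emph{null triple} on $C$ is a triple $\omega=(\omega_1,\omega_2,\omega_3)$ of holomorphic forms with $\omega_1^2+\omega_2^2+\omega_3^2=0$. Put $V=H^1(C,\R)\otimes\R^3$, and let $Q$ be the symplectic form on $V$ given by the cup product and the scalar product. The cohomology class of $\omega$ is a vector $w\in V^{1,0}\subset V_\C$. In a family of curves the spaces $V$ are identified by parallel transport.

\begin{Prop}\label{prop:null}
Consider a smooth projective family of curves over a quasi-projective variety. Let $\omega(s)$ be null triples on the fibers over a real analytic arc, depending analytically on $s$. Suppose that $\dot w(s)\in i\Lambda$ for all $s$, where $\Lambda\subset V$ is a fixed $Q$-isotropic subspace. Then $w(s)$ is constant.
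\end{Prop}

We need a lemma of Ax--Schanuel type. Let $\mathcal V$ be an algebraic vector bundle with an algebraic flat connection on a smooth irreducible complex variety $Y$. Let $V_\C$ be a reference fiber, and $G\subset GL(V_\C)$ the identity component of the Zariski closure of the monodromy group. Denote its Lie algebra by $\mathfrak g$. By parallel transport, an algebraic section of $\mathcal V$ becomes a multivalued holomorphic map $w\colon Y\to V_\C$.

\begin{Lem}\label{lem:ax}
Assume that $G$ is semisimple. Suppose that $w$ takes a Zariski dense real analytic arc of $Y$ into a translate of a complex subspace $\Lambda_\C\subset V_\C$. Then at all points $y$ of some subarc
\[
 \mathfrak g\,w(y)\subseteq dw(T_yY)+\Lambda_\C .
\]
\end{Lem}

The proof, given in Appendix~\ref{app:ax}, is the argument of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite[Theorem A]{bcfn}, which extends that of Ax \cite{ax}.

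\begin{proof}[Proof of Proposition~\ref{prop:null}]
By analyticity it suffices to treat any subarc. Pairs consisting of a fiber and a null triple on it form an algebraic variety. Let $Y$ be the smooth part of the Zariski closure of our arc in this variety, and pass to a subarc lying in $Y$. Over $Y$ we have a family of curves, the sum $\mathcal V$ of three copies of its de Rham bundle with the Gauss--Manin connection, and the tautological section $\omega$. The group $G$ is semisimple by Deligne's theorem \cite[4.2.9]{deligne71}.

1. For $v\in T_yY$, let $\vartheta_v\colon V^{1,0}\to V^{0,1}$ be the derivative of the Hodge filtration in the direction $v$. Extend it by zero on $V^{0,1}$. It is the cup product with the Kodaira--Spencer class of $v$, and $(\partial_vw)^{0,1}=\vartheta_vw$. The number $Q(w,\partial_vw)=Q(w,\vartheta_vw)$ is, up to a constant factor, the Serre pairing of this class with $\sum\omega_k^2=0$. Thus $Q(w,dw)=0$ on $Y$. Taking the exterior derivative, we see that $dw(T_yY)$ is isotropic. (This property of periods of minimal surfaces is well known, cf.\ \cite{ap,ejiri}.)

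2. The vector $\dot w$ belongs to both isotropic subspaces $dw(T_yY)$ and $\Lambda_\C$. By Lemma~\ref{lem:ax}, on a subarc
\begin{equation}\label{orth}
 Q(\xi w,\dot w)=0\qquad\text{for all }\xi\in\mathfrak g .
\end{equation}

3. We recall why $\vartheta_v\in\mathfrak g$. A $G$-invariant tensor, that is, an invariant element of $V_\C^{\otimes a}\otimes(V_\C^*)^{\otimes b}$, defines a global flat section over a finite cover of $Y$. By the theorem of the fixed part \cite[Theorem 7.22]{schmid}, its Hodge components are flat too. A flat section of pure type $(p,q)$ is annihilated by $\vartheta_v$, because the result is the component of type $(p-1,q+1)$ of its derivative. So $\vartheta_v$ annihilates all $G$-invariant tensors. A reductive group is the stabilizer of its invariant tensors \cite[Proposition 3.1]{deligne82}, and the claim follows.

4. Apply \eqref{orth} to $\xi=\vartheta_v$, where $v$ is the velocity of the arc. Then $\xi w=\dot w^{0,1}$. As $\dot w$ is purely imaginary, $\dot w^{1,0}=-\overline{\dot w^{0,1}}$. Hence
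\[
 0=Q(\dot w^{0,1},\dot w)=-Q\bigl(\dot w^{0,1},\overline{\dot w^{0,1}}\bigr).
\]
By the Riemann bilinear relations $\dot w^{0,1}=0$, and so $\dot w=0$.
\end{proof}

\subsection{Demonstration of Theorem~\ref{thm:rational}}
Let $\Gamma$ be rational and non-planar. If $\cD(\Gamma)$ is infinite, one of its cells has positive dimension. Then there is a one-parameter analytic family $X_s\in\cD(\Gamma)$ with $\dot t\ne0$.

1. Take the base point at $\infty\in I_n$. By \eqref{reflect}, continuation along a loop $\gamma$ multiplies $dF$ by a matrix $M_\gamma$, a product of the $R_j$. The homomorphism $M$ has finite image. Let $C_s$ be the compact Riemann surface which is the covering of the sphere associated with $\ker M$, branched over $\Sg(s)$. By the Riemann existence theorem, these surfaces are fibers of a smooth projective family over a finite cover of the configuration space of $n$ points in $\C$ (a Hurwitz space).

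The form $dF_s$ lifts to a null triple $\omega(s)$ on $C_s$. It is regular at the ramification points by Lemma~\ref{lem:vertex}. Its real periods are the translations obtained by composing half-turns about the lines of the edges. Thus $\Re w(s)$ depends only on $\Gamma$. A holomorphic form is determined by its real periods, so $\omega(s)$ is analytic in $s$.

2. By \eqref{reflect}, $M_{\bar\gamma}=R_nM_\gamma R_n$. Hence complex conjugation lifts to an antiholomorphic involution $\iota$ of $C_s$, with $\iota^*\omega=R_n\bar\omega$. The operator $\tau=R_n\iota^*$ on $V$ does not depend on $s$, and $\tau w=\bar w$. Since $\iota$ reverses the orientation, $\tau$ changes the sign of $Q$. Its $(-1)$-eigenspace $\Lambda$ is therefore isotropic, and $\Im w(s)\in\Lambda$. By Proposition~\ref{prop:null}, the imaginary periods are constant as well.

3. Let $\sigma_j(y)=-R_jy+2h_je_j$ be the reflection in the plane $\ip y{e_j}=h_j$. By \eqref{reflect}, continuation of $X^*$ from $\HH$ along a loop crossing successively $I_{j_1},\dots,I_{j_{2k}}$ gives $\sigma_{j_1}\cdots\sigma_{j_{2k}}X^*$.

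Consider a word in the $\sigma_j$ with trivial linear part. It has even length, the corresponding loop lies in $\ker M$, and the translation part of the word is an imaginary period of $\omega$. This translation is linear in $(h_1,\dots,h_n)$ and does not depend on $s$. It therefore vanishes when the $h_j$ are replaced by $\dot h_j$.

It follows that the group generated by the reflections in the planes $\ip y{e_j}=\dot h_j$ contains no nontrivial translations. Its linear part is finite, so the group is finite and has a fixed point $c$. Then $\dot h_j=\ip c{e_j}$ for all $j$, and Lemma~\ref{lem:rigid} gives $\dot t=0$.

This contradiction shows that all cells of $\cD(\Gamma)$ are points. Their number is at most $N(n)$.\qed

\begin{Rem}
For a polygon which is not rational there is no such compact covering, and the homomorphism $M$ in general has an infinite orbit under the braid group. The semisimplicity theorem and the theorem of the fixed part are then unavailable. This is what prevents us from treating all polygons.
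\end{Rem}

\appendix

\section{Dependence on parameters}\label{app:analytic}

We prove Lemma~\ref{lem:analytic} near a parameter value $s_0$ and a point $z_0\in\overline\HH\smallsetminus\Sg(s_0)$. Regard $\overline\HH$ as a hemisphere. Let $\mathcal E_s$ be the space of Sobolev $H^1$ maps $\overline\HH\to\R^3$ whose trace on $I_j(s)$ is parallel to $e_j$ for each $j$. It contains no nonzero constants, so the Dirichlet form is coercive on it.

By Lemma~\ref{lem:vertex}, $X_s$ has finite Dirichlet integral. It is orthogonal to $\mathcal E_s$ with respect to the Dirichlet form. For elements vanishing near $\Sg(s)$ this follows from Green's formula, as the normal derivative of $X_s$ on $I_j$ is orthogonal to $e_j$. Such elements are dense: truncation of the norm and multiplication by logarithmic cutoff functions preserve the boundary conditions.

Choose real bump functions $\chi_j$ with disjoint supports, equal to $1$ near $t_j(s_0)$ and to $0$ near $z_0$ and $\infty$. For $s$ close to $s_0$ the map
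\[
 \psi_s(z)=z+\sum_j\bigl(t_j(s)-t_j(s_0)\bigr)\chi_j(z)
\]
is a diffeomorphism of $\overline\HH$ taking $I_j(s_0)$ onto $I_j(s)$. Choose also a smooth partition of unity $\{\varphi_j\}$ such that $\varphi_j$ vanishes on all intervals $I_k(s_0)$ with $k\ne j-1,j$. Then
\[
 X_s\circ\psi_s-\sum_j\varphi_jP_j(s)\in\mathcal E_{s_0}.
\]
This element solves a coercive linear problem in a fixed Hilbert space, with the bilinear form and the right-hand side analytic in $s$. By the Lax--Milgram theorem it depends analytically on $s$.

Near $z_0$ the map $X_s\circ\psi_s=X_s$ is harmonic, after reflection if $z_0$ is a boundary point. Hence it is analytic in $(s,z)$ there. The same holds for $X_s^*$, obtained by integration, and so for $h_j$ and $P_j^*$. By \eqref{reflect} and \eqref{vertex}, $g_j$ is analytic in $(s,\zeta)$ near a small circle $|\zeta|=\text{const}$. The Cauchy formula extends this to the interior of the circle.\qed

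\section{Holomorphic discs with a common boundary}\label{app:boundary}

We prove Lemma~\ref{lem:boundary} by a degree argument. It is akin to the exclusion of false branch points in \cite{gor}.

1. The common boundary curve projects bijectively onto $\Gamma$. Let $Z_j$ be its point over $P_j$, and $Z=\{Z_1,\dots,Z_n\}$. The irreducible germs of analytic curves at points of $\C^3\smallsetminus Z$ form a Hausdorff one-dimensional complex manifold, the charts being the normalizations of the germs. Let $\pi$ be the map sending a germ to its base point.

Each $F_k$, $k=0,1$, lifts to a map $\widetilde F_k$ of the connected set $\overline\HH\smallsetminus F_k^{-1}(Z)$ into this manifold. The lift is proper, and it is holomorphic up to the boundary intervals. A regular real analytic arc determines its complexification. Hence the two lifts of each edge agree outside a discrete set, and so everywhere. We obtain oriented arcs $\gamma_1,\dots,\gamma_n$, common to both maps, lying in one connected component $\cR$. They are disjoint and properly embedded, because $\Re\circ\,\pi$ takes them homeomorphically onto the open edges of $\Gamma$.

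2. Fix one of the two lifts $\widetilde F$. For a point of $\cR$ outside the arcs, let $m$ be the number of its preimages, counted with multiplicities. This function is finite and locally constant. If $m_j$ is its value on the left of $\gamma_j$, then its value on the right is $m_j-1$.

For $\nu\ge1$, the oriented boundary of the region $\{m\ge\nu\}$ consists of the arcs with $m_j=\nu$. Let $\varphi$ be a smooth function on $\C^3$ which is constant near each $Z_j$. The form $\pi^*d\varphi$ has compact support in the closure of this region, since the closure lies in the image of $\widetilde F$. By the Stokes formula,
\[
 \sum_{m_j=\nu}\bigl(\varphi(Z_{j+1})-\varphi(Z_j)\bigr)=0 .
\]
The values $\varphi(Z_j)$ are arbitrary, so all $m_j$ are equal. Thus $m$ takes only the two values $m_1$ and $m_1-1$.

3. Suppose $m_1>1$. Then $\widetilde F$ is onto $\cR$. Take a polynomial $P$ on $\C^3$ which vanishes on $Z$ but not identically on the disc. The modulus of $P\circ\pi$ attains a positive maximum on $\cR$, so this function is a nonzero constant. But it tends to zero at the ends of the arcs, a contradiction.

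Hence $m_1=1$. Being open, the restriction of $\widetilde F$ to the interior misses the arcs. It is therefore a biholomorphism onto the region $\{m=1\}$, which is the union of the complementary components lying on the left of the arcs. This region is the same for both lifts.

The map $\psi=\widetilde F_1^{-1}\circ\widetilde F_0$ is thus a biholomorphism between the complements of two discrete subsets of $\HH$. It extends to an automorphism of $\HH$ with $X_1\circ\psi=X_0$. By the normalization, $\psi$ fixes $-1,0,1$, and so it is the identity.\qed

\section{Zariski dense arcs in flat bundles}\label{app:ax}

We prove Lemma~\ref{lem:ax}. Let $\mathcal P\to Y$ be the algebraic bundle whose fiber over $y$ consists of the isomorphisms $p\colon\mathcal V_y\to V_\C$. Parallel transport to the reference fiber is a multivalued section $\sigma$ of $\mathcal P$. Writing $p=g\,\sigma(y)$, we get a multivalued holomorphic map $g\colon\mathcal P\to GL(V_\C)$. Its branches differ by right multiplication by monodromy operators. The form $\theta=dg\cdot g^{-1}$ is single-valued and algebraic. Indeed, in a local algebraic frame $d\sigma=\sigma\Omega$ with an algebraic matrix form $\Omega$, and $\theta=dp\cdot p^{-1}-p\,\Omega p^{-1}$.

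1. Lift the arc to $\mathcal P$ by $\sigma$. The Zariski closure of the lift is irreducible and dominates $Y$. Let $W$ be its Zariski open subset on which it is smooth and the restriction of $\theta$ has maximal rank. Pass to a subarc lying in $W$. By analyticity, every subarc is Zariski dense in $W$.

The subspace $\mathfrak h_p=\theta(T_pW)$ depends algebraically on $p\in W$. Near a point of the arc, $g|_W$ is a submersion onto a submanifold $S\subset GL(V_\C)$, and $\mathfrak h_p=(T_{g(p)}S)\,g(p)^{-1}$. Along the arc $g=1$, so $\mathfrak h_p$ is constant there. By density it equals a fixed subspace $\mathfrak h$ on all of $W$.

2. The right-invariant vector fields defined by $\mathfrak h$ are tangent to $S$ and span its tangent spaces. Hence $\mathfrak h$ is a Lie subalgebra. Let $H$ be the corresponding connected Lie subgroup. Since $dg\cdot g^{-1}\in\mathfrak h$ on $W$, the continuation of $g$ from the arc along any path in $W$ stays in $H$. Thus $H$ contains the monodromy operators of all loops in $W$.

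The morphism $W\to Y$ is dominant, so these loops give a subgroup of finite index in $\pi_1(Y)$. Therefore the Zariski closure of $H$ contains $G$. Its Lie algebra $\bar{\mathfrak h}$ satisfies $[\bar{\mathfrak h},\bar{\mathfrak h}]=[\mathfrak h,\mathfrak h]$ by Chevalley's theorem \cite[Corollary 7.9]{borel}. As $G$ is semisimple, $\mathfrak g=[\mathfrak g,\mathfrak g]\subseteq\mathfrak h$.

3. Applying $p$ to the given section of $\mathcal V$, we obtain a regular map on $\mathcal P$, equal to $g\,w(y)$. It takes the lifted arc into a translate of $\Lambda_\C$, hence it takes all of $W$ there. Let $\xi\in\mathfrak g$. At a point of the arc choose a tangent vector to $W$ on which $\theta$ equals $\xi$, and let $v\in T_yY$ be its projection. Differentiation along this vector gives $\xi w+\partial_vw\in\Lambda_\C$, as required.\qed

\end{document}
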